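# Localization up to the Band Edge for the Weakly Coupled Anderson Hamiltonian in Dimensions Five and Higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+V$ on $\mathbb Z^d$, $d\ge5$, where $V$ is a lattice white noise of variance $\lambda^2$. Let $\mathfrak S$ be the best constant in the $\ell^4$ Sobolev inequality on $\mathbb Z^d$, and let $\Gamma=\exp(-\mathfrak S^2/2\lambda^2)$. We prove that, as $\lambda\to0$, the renormalized band edge $E_*$ is a spectral line of width $\Gamma^{1+o(1)}$. We then prove Anderson localization at all energies $E\le E_*-\Gamma^{1-o(1)}$, and show that near the edge the Green's function decays on the length scale $(E_*-E)^{-1/2}$. Localization thus persists until the edge ceases to be resolved, whereas earlier weak-disorder results stop at a distance that is a power of $\lambda$. At the energies reached here, a cube of the size of the decay length contains exponentially many eigenvalues below $E$, so the Lifshitz tail argument is not available. As an application, we find a phase transition with an explicit threshold for the Anderson Hamiltonian with asymptotically singular noise in $d\ge5$.

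## 1 Introduction

### 1.1 The Lattice AH and PAM

Let $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$ be the Laplacian on $\mathbb Z^d$, and let $(V_x)$ be independent centered Gaussian variables of variance $\lambda^2$. The Anderson Hamiltonian (AH) and the total mass of the parabolic Anderson model (PAM) are
$$H=-\Delta+V\qquad\text{and}\qquad U(t)=(e^{-tH}\mathbf 1)(0).\tag{1.1}$$
The spectrum of $H$ is $[0,4d]$ if $\lambda=0$, and $\mathbb R$ if $\lambda>0$. The states far below zero sit in isolated wells of $V$ and cause the intermittency of the PAM [18]. For small $\lambda$, a shifted remnant of the edge at $0$ is expected to separate these states from extended ones. This raises two questions.

**Problem 1.1 (Band Edge).** Locate the edge as $\lambda\to0$, and determine how sharply it is defined.

**Problem 1.2 (Localization).** Determine how close to the edge localization persists, and how fast the decay length grows there.

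### 1.2 White Noise and Weak Disorder

Let $\xi_\varepsilon$ be the lattice white noise on $\varepsilon\mathbb Z^d$, with variance $\varepsilon^{-d}$ per site. After a change of scale,
$$H_\varepsilon:=-\Delta_\varepsilon+\sigma\xi_\varepsilon=\varepsilon^{-2}H,\qquad \lambda=\sigma\varepsilon^{(4-d)/2}.\tag{1.2}$$
For $d\le3$, the AH with white noise therefore describes the edge of $H$ at weak disorder, on the energy scale $\lambda^{4/(4-d)}$. See [9, 15, 16] for its spectral theory.

Gaudreau Lamarre [13] studied the extreme eigenvalues of the AH with mollified noise when $\varepsilon\to0$ together with the volume going to infinity. For $d\le3$ he found a transition to a phase governed by the Gagliardo–Nirenberg–Sobolev constant. For $d\ge4$ he found no transition, and he left the lattice regularization open. His coupling is $\sigma=1$, which for $d\ge5$ means $\lambda\to\infty$ in (1.2). The counterpart of the singular regime in these dimensions is $\lambda\to0$. In $d=4$, with $\lambda^2$ of order $1/|\log\varepsilon|$, Gabriel and Rosati [12] analyzed the expansion of the Green's function term by term. Deng and Shen [8] then proved Gaussian fluctuations when $\lambda^2|\log\varepsilon|$ is small.

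Problem 1.2 has been studied, mostly for bounded potentials, by Aizenman [2], Wang [25], Klopp [17] and Elgart [10]. Completing an argument of Spencer, Elgart proved localization in $d=3$ up to a distance $\lambda^{4-o(1)}$ from the renormalized edge, which is essentially the white noise scale. To our knowledge, all previous results in $d\ge5$ also stop at a distance that is a power of $\lambda$. The physics literature [21, 24] predicts that in high dimensions the edge is blurred only by exponentially rare wells.

### 1.3 Main Results

From now on $d\ge5$. We write $\mathcal E(\varphi)=\langle\varphi,-\Delta\varphi\rangle$ and $\mathfrak g(x)=(-\Delta)^{-1}(0,x)$.

#### 1.3.1 The Band Edge

**Definition 1.3 (Variational Constant).** With the infimum taken over nonzero finitely supported functions on $\mathbb Z^d$, let
$$\mathfrak S:=\inf_\varphi\frac{\mathcal E(\varphi)}{\|\varphi\|_4^2},\qquad \Gamma:=\exp\Big(-\frac{\mathfrak S^2}{2\lambda^2}\Big).$$
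The Sobolev inequality gives $\mathfrak S>0$, because $2d/(d-2)\le4$.

**Definition 1.4 (Band Edge).** Let $\mathbf H=-\Delta+V_0$ act on $L^2(\mathbf P)$, where $\Delta$ is formed with the shifts of $V$. Let $\nu$ be the spectral measure of $\mathbf H$ at the constant function $\mathbf 1$. The band edge $E_*=E_*(\lambda)$ is the smallest median of $\nu$.

The probability measure $\nu$ is the spectral function at zero momentum. It is related to the PAM by $\mathbf E[U(t)]=\int e^{-tE}\nu(dE)$, and it equals $\delta_0$ when $\lambda=0$.

**Theorem 1.5 (Band Edge).** *For every $\theta>0$, as $\lambda\to0$,*
$$\nu\big([E_*-\Gamma^{1-\theta},E_*+\Gamma^{1-\theta}]\big)\to1,\tag{1.3}$$
$$\sup_{E\in\mathbb R}\nu\big([E,E+\Gamma^{1+\theta}]\big)\to0.\tag{1.4}$$
*Moreover, $E_*=-\mathfrak g(0)\lambda^2+O(\lambda^3)$.*

#### 1.3.2 Localization

For $\Omega\subset\mathbb Z^d$, let $H_\Omega=\mathbf 1_\Omega H\mathbf 1_\Omega$ on $\ell^2(\Omega)$, and let $G_\Omega(x,y;z)$ be the kernel of $(H_\Omega-z)^{-1}$. We use $|x|$ for the $\ell^\infty$ norm and $Q_r(x)$ for the cube of radius $r$ around $x$.

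**Theorem 1.6 (Localization).** *For every $\theta>0$ there are $s\in(0,1)$ and $c,C,\lambda_0>0$ such that the following holds for $\lambda<\lambda_0$ and $\Gamma^{1-\theta}\le\delta\le1$.*

1. *For every $E\le E_*-\delta$, every finite $\Omega$, and all $x,y\in\Omega$ with $|x-y|\ge C\lambda^{-2}\delta^{-1/2}$,*
$$\mathbf E\big[|G_\Omega(x,y;E)|^s\big]\le e^{-c\sqrt\delta\,|x-y|}.\tag{1.5}$$

2. *For every bounded interval $I\subset(-\infty,E_*-\delta]$ there is $A=A(I,\lambda)<\infty$ such that*
$$\mathbf E\Big[\sup_{t\in\mathbb R}\big|\langle\delta_x,e^{-itH}\mathbf 1_I(H)\delta_y\rangle\big|\Big]\le Ae^{-c\sqrt\delta\,|x-y|}.$$
*Almost surely, the spectrum of $H$ in $(-\infty,E_*-\Gamma^{1-\theta}]$ is pure point, with exponentially decaying eigenfunctions.*

3. *Uniformly in $\delta$, in $|x|\le\delta^{-1/2}$ and in $n\ge\Gamma^{-3}$,*
$$\mathbf P\big[G_{Q_n(0)}(0,x;E_*-\delta)\ge c(1+|x|)^{2-d}\big]\to1\qquad\text{as }\lambda\to0.$$

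**Remark 1.7.** By (1.4), the edge is not resolved on scales below $\Gamma^{1+o(1)}$. In this sense the exponent $1-\theta$ in Theorem 1.6 is the natural limit. Part 3 shows that exponential decay does not set in before the distance $\delta^{-1/2}$. The decay length thus has the mean-field exponent $1/2$ over an exponentially large range of scales.

#### 1.3.3 Density of States

Let $N(E)=\mathbf E\langle\delta_0,\mathbf 1_{(-\infty,E]}(H)\delta_0\rangle$ be the integrated density of states.

**Theorem 1.8.** *For every $\theta>0$ there are $c,C,\delta_0>0$ such that, for small $\lambda$ and $\Gamma^{1-\theta}\le\delta\le1$,*
$$c\,\delta^{d/2}-\Gamma^{1-\theta}\le N(E_*+\delta)\le C\delta^{d/2}+\Gamma^{1-\theta},\qquad N(E_*-\delta_0)\ge\Gamma^{1+\theta}.$$

**Remark 1.9.** The Lifshitz tail route to localization, as in [10, 17], requires that a cube slightly larger than the decay length typically has no spectrum below $E$. At $E=E_*-\delta$, a cube of side $\delta^{-1/2}$ has about $N(E)\delta^{-d/2}$ eigenvalues below $E$. By Theorem 1.8 this number is exponentially large as soon as $\delta\le\Gamma^{2/d+\theta}$. Theorem 1.6 continues down to $\delta=\Gamma^{1-\theta}$.

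### 1.4 Other Results and Applications

#### 1.4.1 A Phase Transition

In (1.2), choose $\sigma$ so that $\lambda^2=\beta^2/|\log\varepsilon|$. Then $\Gamma=\varepsilon^{\mathfrak S^2/2\beta^2}$, and
$$M_\varepsilon(c):=\mathbf E\big[\big((H_\varepsilon+c-z)^{-1}\mathbf 1\big)(0)\big]=\int\frac{\nu(dE)}{\varepsilon^{-2}E+c-z}.$$
Comparing $\Gamma$ with $\varepsilon^2$ in Theorem 1.5 gives the following.

**Corollary 1.10.** *Fix $z\in\mathbb C\setminus\mathbb R$. If $\beta<\mathfrak S/2$, then $M_\varepsilon(-\varepsilon^{-2}E_*)$ converges to $-1/z$, its value for the free Laplacian. If $\beta>\mathfrak S/2$, then $\sup_{c\in\mathbb R}|M_\varepsilon(c)|\to0$, so no renormalization constant gives a nonzero limit.*

At weak coupling, the asymptotically singular AH therefore does have a phase transition in $d\ge5$. As in [13], the relevant constant comes from an $\ell^4$ inequality.

#### 1.4.2 The Mobility Edge

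The heuristics of Section 2 suggest that the mobility edge lies within $\Gamma^{1-o(1)}$ of $E_*$. We prove only the localized half of this statement, and we do not prove delocalization at any energy. The preprint [22] announces absolutely continuous spectrum at weak disorder, for uniform potentials in $d\ge3$, on an interval independent of $\lambda$. Our method does not cover $d=4$, where $\mathfrak g\notin\ell^2$ and wells of all sizes compete.

#### 1.4.3 Related Techniques

We use the fractional moment method of Aizenman and Molchanov [4], in the self-avoiding form found for instance in [23], and the finite-volume criterion of [5]. Running that method on a sparse set of sites recalls the trimmed Anderson model [11]. Controlling a corrector through its sensitivity to the noise is standard in stochastic homogenization [14]. The use of an imaginary potential in Section 8 is inspired by Lloyd's model [20].

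### 1.5 Organization

Section 2 describes the proof, and Section 3 collects notation and classical results. Section 4 studies the Hamiltonian with its wells filled in, and Section 5 restores the wells. Section 6 proves (1.3) and Theorem 1.8, Section 7 proves Theorem 1.6, and Section 8 proves (1.4). The expansion of $E_*$ is in the Appendix.

## 2 Proof Strategy

This section is heuristic and is not used in the proofs.

### 2.1 Wells

A potential $h$ can bind a state only if $\|h\|_2\ge\mathfrak S$. Wells that bind therefore have density about $\Gamma$, and the cheapest ones have bounded size. We fill in every well whose local $\ell^2$ norm comes close to $\mathfrak S$.

Because $\mathfrak g\in\ell^2$, the ground state of the filled Hamiltonian stays bounded above and below on exponentially large tori. The filled Hamiltonian is then conjugate to a uniformly elliptic operator. At a distance $\delta$ below its ground state energy, its Green's function is comparable to $|x|^{2-d}e^{-\sqrt\delta|x|}$.

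### 2.2 Resonances

The wells form a dilute Anderson model whose hopping is this Green's function. The resonance criterion of [1] predicts localization when
$$\Gamma\sum_x|x|^{2-d}e^{-\sqrt\delta|x|}\approx\Gamma/\delta\ll1.$$
This is much weaker than the condition $\Gamma\delta^{-d/2}\ll1$ that there be no well within a decay length. To exploit it, we keep a small independent part of the noise in reserve on the wells, and we take fractional moments of order close to $1$.

### 2.3 Absorption

For (1.4), we add an imaginary potential of size $\gamma$ on the nearly critical wells. By a Gaussian integration by parts, this affects the averaged resolvent only as much as a perturbation of size $\gamma\Gamma$ would.

However, a fraction $\gamma$ of these wells is resonant within $\gamma$, and such a well amplifies the wave by $1/\gamma$. The absorption rate is therefore $\gamma\cdot\gamma\Gamma\cdot\gamma^{-2}=\Gamma$, however small $\gamma$ is. So the line must already have had width $\Gamma$.

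## 3 Setup and Notation

### 3.1 Basic Notations

All theorems become stronger as $\theta$ decreases. We therefore fix $0<\theta<1/(10d)$ and set
$$\kappa=\frac\theta{24},\qquad s=1-\frac{\theta}{20d},\qquad p=\Gamma^{1-\theta/4},\qquad \rho=\Gamma^{-1/(2d)}.$$
Constants $c,C$ depend only on $d$ and $\theta$, and $\lambda$ is always small. An event has *overwhelming probability* if, for every $n$, it fails with probability at most $\Gamma^n$ once $\lambda$ is small.

Let $L$ be any integer in $[\Gamma^{-3},2\Gamma^{-3}]$, and let $\mathbb T=(\mathbb Z/L\mathbb Z)^d$. Unless stated otherwise, operators act on $\ell^2(\mathbb T)$, and $|x-y|$ is the distance in $\mathbb T$. We write $G=G_{\mathbb T}$.

Since $d\ge5$, the function $(1+|x|)^{2-d}$ belongs to $\ell^{7/4}\subset\ell^2$. We recall that $\mathfrak g(x)\le C(1+|x|)^{2-d}$.

### 3.2 Classical Results

**(R1) Gaussian concentration** [19]. If $F$ is an $a$-Lipschitz function of a standard Gaussian vector, then $F$ deviates from its mean, or from its median, by more than $t$ with probability at most $2e^{-t^2/2a^2}$.

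**(R2) Combes–Thomas estimate** [6]. If $W$ is bounded and $-\Delta+W\ge\mu$ on $\ell^2(\mathbb Z^d)$, with $0<\mu\le1$, then $|(-\Delta+W)^{-1}(x,y)|\le C\mu^{-1}e^{-c\mu|x-y|}$.

**(R3) Gaussian bounds** [7]. Put conductances in $[b^{-1},b]$ on the edges of $\mathbb Z^d$ and on a loop at each vertex, and let $P$ be the associated Markov kernel. If $n\ge1$ is at least the graph distance from $x$ to $y$, then
$$cn^{-d/2}e^{-C|x-y|^2/n}\le P^n(x,y)\le Cn^{-d/2}e^{-c|x-y|^2/n}.$$
The constants depend only on $d$ and $b$.

**(R4) A priori bound** [4, 6]. Let $s'\in(0,1)$, let $\Omega$ be finite and $E\in\mathbb R$. The expectation of $|G_\Omega(x,y;E)|^{s'}$ over $V_x$ and $V_y$ alone is at most $C_{s'}\lambda^{-s'}$.

**(R5) Dynamical localization** [2], [5, Appendix A], [6, Chapter 7]. Suppose that $\mathbf E|G_\Omega(x,y;E)|^s\le Ae^{-\mu|x-y|}$, uniformly in finite $\Omega$ and in $E$ in a bounded interval $I$. Then the bound in Theorem 1.6(2) holds on $I$ with rate $c(s)\mu$. Moreover, the spectrum in $I$ is almost surely pure point, with exponentially decaying eigenfunctions.

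**(R6) Weak $L^1$ bound** [3, Lemma 3.1]. If $X$ is an $n\times n$ matrix with $\operatorname{Im}X<0$, then the set $\{t\in\mathbb R:\|(X+t)^{-1}\|>b\}$ has Lebesgue measure at most $C_n/b$.

### 3.3 Reduction to the Torus

Let $\nu_{\mathbb T}$ be the expected spectral measure of $H_{\mathbb T}$ at the unit vector $L^{-d/2}\mathbf 1$.

**Lemma 3.1.** *Let $I$ be an interval of length at most $1$, and let $I^+$ be its $\Gamma^2$-neighborhood. Then $\nu(I)\le\nu_{\mathbb T}(I^+)+o(1)$ and $\nu_{\mathbb T}(I)\le\nu(I^+)+o(1)$, uniformly in $I$.*

*Proof.* The Fourier transforms of both measures have the form $\mathbf E[(e^{-itH}\mathbf 1)(0)]$. Expand them in powers of the hopping term. The term of order $n$ is a sum over paths of $n$ steps, and it is bounded by $(2d|t|)^n/n!$. The terms with $n<L$ are the same on $\mathbb T$ and on $\mathbb Z^d$. The transforms therefore differ by at most $4\cdot2^{-L}$ for $|t|\le L/(12d)$.

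Take a $\Gamma^{-2}$-Lipschitz function between $\mathbf 1_I$ and $\mathbf 1_{I^+}$. Convolve it with a rescaled Schwartz kernel whose Fourier transform is supported in this range of $t$. The function changes by at most $C\Gamma^{-2}/L=o(1)$, and the two integrals of the convolved function differ by $o(1)$. ∎

## 4 The Filled Hamiltonian

Let $R=\lfloor\lambda^{-1/d}\rfloor$ and $m=R^{-1/4}$.

**Definition 4.1.** A potential $W$ on $\mathbb T$ is *admissible* if $\|W\|_{\ell^2(Q_R(x))}\le(1-\kappa)\mathfrak S$ for every $x$. We write $\tilde H=-\Delta+W$, and $\tilde G_\Omega$ for the resolvent kernels of its restrictions. We let $E_0$ be its lowest eigenvalue and $\psi>0$ its ground state. Finally,
$$\bar\psi=m^2(-\Delta+m^2)^{-1}\psi,$$
and $\psi$ is normalized by $\sum_x\log\bar\psi(x)=0$.

Write $V=V'+V''$, where $V'$ and $V''$ are independent white noises of variances $\lambda^2-\lambda^4$ and $\lambda^4$. Set
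$$n_x=\|V'\|_{\ell^2(Q_{2R}(x))},\qquad \mathcal D=\{x:n_x>(1-3\kappa)\mathfrak S\}.$$
Let $\hat V$ equal $V''$ outside $\mathcal D$, and an independent copy of $V''$ on $\mathcal D$. Then $(V',\hat V)$ has the law of $(V',V'')$. Let $\mathcal F=\sigma(V',\hat V)$. Conditionally on $\mathcal F$, the variables $(V''_x)_{x\in\mathcal D}$ are independent $N(0,\lambda^4)$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ below $(1-3\kappa)\mathfrak S$ and $0$ above $(1-2\kappa)\mathfrak S$. The *filled potential* and the *well potential* are
$$W_x=\chi(n_x)V'_x+\max\{-\lambda^{3/4},\min\{\hat V_x,\lambda^{3/4}\}\},\qquad J=V-W.$$

If a cube of radius $R$ contains a site $x$ with $n_x\le(1-2\kappa)\mathfrak S$, then the cube lies in $Q_{2R}(x)$. Hence
$$\sum_{x\in Q_R(y)}(V'_x)^2\,\mathbf 1_{\{n_x\le(1-2\kappa)\mathfrak S\}}\le(1-2\kappa)^2\mathfrak S^2\qquad\text{for all }y.\tag{4.1}$$
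Since $|Q_R|\le C/\lambda$, it follows that $W$ is always admissible.

The main result of this section is the following.

**Proposition 4.2.** *We have $\mathbf P[x\in\mathcal D]\le p$. There are a deterministic $\bar E=O(R^{-2})$ and an event $\mathcal G\in\mathcal F$ of overwhelming probability on which the following hold.*

- *(a) $J=0$ outside $\mathcal D$. For $x\in\mathcal D$, the variable $J_x-V''_x$ is $\mathcal F$-measurable and bounded by $2/\lambda$.*
- *(b) Every cube of radius $\lambda^{-2}\rho$ contains at most $n_0:=\lambda^{-3/2}$ sites of $\mathcal D$. Every cube of radius $r$ contains at most $\lambda^{-4}(1+pr^d)$ sites of $\mathcal D$.*
- *(c) $c\le\psi\le C$, $\ \|\psi-\mathbf 1\|_2^2=o(L^d)$, and $|E_0-\bar E|\le L^{-2}$.*

The proof relies on two deterministic lemmas.

### 4.1 Deterministic Estimates

**Lemma 4.3.** *Suppose that $c\le\psi\le C$. Then the $k$-th eigenvalue of $\tilde H-E_0$ is comparable to the $k$-th eigenvalue of $-\Delta$, uniformly in $k$. Moreover, if $L^{-2}\le\delta\le2$, $\Omega\subset\mathbb T$ and $\operatorname{Re}z\le E_0-\delta$, then*
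$$|\tilde G_\Omega(x,y;z)|\le\tilde G_{\mathbb T}(x,y;E_0-\delta)\le C(1+|x-y|)^{2-d}e^{-c\sqrt\delta|x-y|}.\tag{4.2}$$
*For $|x-y|\le2\delta^{-1/2}$, the middle term is at least $c(1+|x-y|)^{2-d}$.*

*Proof.* The ground state transform gives
$$\langle\psi f,(\tilde H-E_0)\psi f\rangle=\sum_{\{x,y\}:\,x\sim y}\psi(x)\psi(y)(f(x)-f(y))^2.$$
The eigenvalue comparison follows by min-max. The first inequality in (4.2) follows from the positivity and domain monotonicity of the heat kernel.

Next, $\psi(\tilde H-E_0+\delta)\psi=\pi(1-P)+\delta\psi^2$. Here $P$ is the walk with conductances $\psi(x)\psi(y)$ and unit loops, and $\pi$ is its reversible measure. The kernel of the inverse decreases as the mass term increases. It therefore lies between two expressions
$$\sum_{n\ge0}(1+b\delta)^{-n-1}P^n(x,y)/\pi(y)$$
with positive constants $b$. Lift $P$ to $\mathbb Z^d$, apply (R3), and sum over $n$ and over the periodic images. The last sum is harmless because $\sqrt\delta L\ge1$. ∎

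**Lemma 4.4.** *If $W$ is admissible, then $|E_0|\le CR^{-2}$. If in addition $\frac12\le\bar\psi\le2$, then $c\le\psi\le C$.*

*Proof.* If $W^1$ is the restriction of $W$ to a cube of radius $R$, then on $\mathbb Z^d$
$$\langle f,(-\Delta+W^1)f\rangle\ge\kappa\,\mathcal E(f)\ge\kappa\mathfrak S\|f\|_4^2.\tag{4.3}$$
The IMS localization formula at scale $R$ gives $E_0\ge-CR^{-2}$. The constant test function gives $E_0\le CR^{-d/2}$.

For the rest of the proof, extend $W$ and $\psi$ periodically to $\mathbb Z^d$. Let $\mathfrak g_m=(-\Delta+m^2)^{-1}$, whose kernel lies between $0$ and $\mathfrak g$.

*Upper bound.* Let $x$ be a maximum point of $\psi$. Let $W^1=W\mathbf 1_{Q_R(x)}$ and $K=(-\Delta+m^2+W^1)^{-1}$. Then
$$\psi=(1+E_0/m^2)f-K(W-W^1)\psi,\qquad f:=m^2K\psi.$$
By (4.3), (R2) and $m^2R=R^{1/2}$, the last term is $o(1)\|\psi\|_\infty$ at $x$. So it suffices to bound $\|f\|_\infty$.

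We have $(1-T)f=\bar\psi$, where $T=-\mathfrak g_mW^1$. Since $\|W^1\|_2\le\mathfrak S$ and $\mathfrak g\in\ell^{7/4}$, the Hölder and Young inequalities show that $T$ is bounded from $\ell^a$ to $\ell^b$ when $a\ge2$ and $1/b=1/a+1/14$. Hence $\|T^k\bar\psi\|_\infty\le C$ for $k\le4$, and $\|T^4\bar\psi\|_4\le C$.

The remainder $f_1=f-\sum_{k=0}^4T^k\bar\psi$ belongs to $\ell^2$ and solves
$$(-\Delta+m^2+W^1)f_1=-W^1T^4\bar\psi.$$
The right side is bounded in $\ell^{4/3}$. Pairing with $f_1$ and using (4.3) gives $\|f_1\|_\infty\le\|f_1\|_4\le C$.

*Lower bound.* We have
$$\psi=(1+E_0/m^2)\bar\psi-\mathfrak g_m(W\psi).\tag{4.4}$$
Fix any $x$, and let $k$ be the uniform probability on $Q_n(x)$, with $n$ fixed. By the upper bound, (R2) and Young's inequality,
$$\langle k,|\mathfrak g_m(W\psi)|\rangle\le C\|k*\mathfrak g\|_2\|W\|_{\ell^2(Q_R(x))}+o(1)\le C|Q_n|^{-1/14}+o(1).$$
If $n$ is a large constant, then (4.4) gives a site $y\in Q_n(x)$ with $\psi(y)\ge1/4$. The eigenvalue equation shows that the values of $\psi$ at neighboring sites differ by a bounded factor. Hence $\psi(x)\ge c$. ∎

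### 4.2 Proof of Proposition 4.2

**Step 1. Parts (a) and (b).** Since $\mathbf E[n_x]\le C\lambda^{1/2}$, (R1) gives $\mathbf P[x\in\mathcal D]\le\Gamma^{(1-3\kappa)^2-o(1)}\le p$. With overwhelming probability, $|\hat V|\le\lambda^{3/4}$ and $|V'|\le1/\lambda$ everywhere. This gives (a).

The events $\{x\in\mathcal D\}$ are independent for sites at mutual distances larger than $4R$. Any set of more than $n_0$ sites contains $k\ge c\lambda^{-1/2}$ such sites. So the first claim in (b) fails for a given cube with probability at most $(C\lambda^{-2d}\rho^dp)^k\le\Gamma^{k/4}$.

For the second claim, split $\mathbb T$ into $C/\lambda$ classes of such sites. A sum of independent Bernoulli variables of mean $\mu$ exceeds $2e\mu+\lambda^{-5/2}$ with probability at most $2^{-\lambda^{-5/2}}$. A union bound over classes and cubes proves (b).

**Step 2. Sensitivity of the ground state.** Let $\Phi=\max_x|\log\bar\psi(x)|$. Consider an admissible $W$ with $\Phi\le1/2$, so that Lemmas 4.3 and 4.4 apply. Let $k_x=m^2(-\Delta+m^2)^{-1}\delta_x$, and put
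$$a=k_x/\bar\psi(x)-k_{x'}/\bar\psi(x').$$
Then $a\perp\psi$, and first-order perturbation theory gives
$$\partial_{W_y}\big(\log\bar\psi(x)-\log\bar\psi(x')\big)=-\psi(y)\big((\tilde H-E_0)^{-1}a\big)(y).$$
The spectral gap of $\tilde H$ is at least $cL^{-2}$. By (4.2) and Young's inequality,
$$\|(\tilde H-E_0)^{-1}a\|_2\le C\|(\tilde H-E_0+L^{-2})^{-1}a\|_2\le C\|a\|_{14/13}\le Cm^{1/7}.$$
The last step uses $\|k_x\|_1=1$ and $\|k_x\|_\infty\le Cm^2$. Averaging over $x'$, and using $\partial_{W_y}E_0=\psi(y)^2/\|\psi\|_2^2$, we obtain
$$\|\nabla_W\log\bar\psi(x)\|_2\le Cm^{1/7},\qquad\|\nabla_WE_0\|_2\le CL^{-d/2}\qquad\text{if }\Phi\le\tfrac12.\tag{4.5}$$

The map $(V',\hat V)\mapsto W$ is $C$-Lipschitz in $\ell^2$. Indeed, a variation $v$ of $V'$ changes $n_x$ by at most $\|v\|_{\ell^2(Q_{2R}(x))}$, and by (4.1)
$$\sum_x(V'_x)^2\chi'(n_x)^2\|v\|^2_{\ell^2(Q_{2R}(x))}\le C\|v\|_2^2.$$
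So $W$ is a $C\lambda$-Lipschitz function of a standard Gaussian vector.

**Step 3. A continuity argument.** For $t\in[0,1]$, let $\bar\psi_t$ and $\Phi_t$ correspond to the admissible potential $tW$. Fix a Lipschitz cutoff $\vartheta$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. By Step 2, the variables
$$\min\{\Phi_t,\tfrac12\}\qquad\text{and}\qquad F_x=\vartheta(\Phi_t)\log\bar\psi_t(x)$$
are globally $C\lambda m^{1/7}$-Lipschitz functions of the Gaussian vector. We have $\mathbf E[F_x]=0$, by translation invariance and the normalization of $\psi$.

Let $q(t)=\mathbf E[\min\{\Phi_t,\frac12\}]$. By (R1), with overwhelming probability uniformly in $t$,
$$\Phi_t\notin(m^{1/14},\tfrac14]\qquad\text{and}\qquad|\min\{\Phi_t,\tfrac12\}-q(t)|\le m^{1/14}.$$
Consequently $q(t)\ne1/8$ for every $t$. Since $q$ is continuous and $q(0)=0$, we get $q(1)<1/8$. Therefore $\Phi\le m^{1/14}$ with overwhelming probability.

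Lemma 4.4 now gives $c\le\psi\le C$. Admissibility implies $\|W\|_2\le CR^{-d/2}L^{d/2}$, so (4.4) gives $\|\psi-\bar\psi\|_2=o(L^{d/2})$. Hence $\|\psi-\mathbf 1\|_2^2=o(L^d)$.

**Step 4. The ground state energy.** Let $\bar E$ be a median of $E_0$, and let $F$ be $\vartheta(\Phi)$ times the truncation of $L^2(E_0-\bar E)$ to $[-1,1]$. Then $0$ is a median of $F$. By (4.5), $F$ is $C\lambda m^{1/7}$-Lipschitz. So $|F|<1$ with overwhelming probability. Together with Step 3, this gives $|E_0-\bar E|\le L^{-2}$. ∎

## 5 Expansion in the Wells

We write $\mathbf E_{\mathcal F}$ for the conditional expectation given $\mathcal F$. Let
$$Z_0=\sum_{0\le k\le n_0}(n_0\lambda^{-6})^k.$$
Since $n_0\log(1/\lambda)=o(\lambda^{-2})$, we have $Z_0=\Gamma^{-o(1)}$.

**Proposition 5.1.** *Let $\Gamma^{1-\theta}\le\delta\le1$, $\operatorname{Re}z\le\bar E-\delta$ and $\Omega\subset\mathbb T$. Put $q_y(v)=J_vG_\Omega(v,y;z)$. There is $\mu=c\sqrt\delta$ such that, on $\mathcal G$, for all $x,y\in\Omega$,*
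$$\sum_ve^{\mu|v-y|}\,\mathbf E_{\mathcal F}|q_y(v)|^s\le2Z_0,\qquad \mathbf E_{\mathcal F}|G_\Omega(x,y;z)|^s\le CZ_0e^{-\mu|x-y|}.\tag{5.1}$$
*If $x$ and $y$ are at distance more than $\rho$ from $\mathcal D$, then also*
$$\mathbf E_{\mathcal F}|G_\Omega(x,y;z)-\tilde G_\Omega(x,y;z)|^s\le\Gamma^{\theta/4}(1+|x-y|)^{(2-d)s}.\tag{5.2}$$

*Proof.* **Step 1. Self-avoiding paths.** By Lemma 4.3, $|\tilde G_\Omega(x,y;z)|^s\le g(x-y)$, where
$$g(x)=C(1+|x|)^{(2-d)s}e^{-2\mu|x|}.$$
For $A\subset\mathcal D\cap\Omega$, let $G^A=(\tilde H_\Omega+J\mathbf 1_A-z)^{-1}$. It exists almost surely, because the determinant is a nonzero polynomial in $(J_v)_{v\in A}$. We have
$$G^A(x,y)=\tilde G_\Omega(x,y)-\sum_{v\in A}\tilde G_\Omega(x,v)J_vG^A(v,y),\tag{5.3}$$
and, for $v\in A$,
$$J_vG^A(v,y)=\frac{J_v}{1+\zeta J_v}\,G^{A\setminus v}(v,y),\qquad \zeta=G^{A\setminus v}(v,v).$$

The operator $G^{A\setminus v}$ does not depend on $J_v$. Given $\mathcal F$, the variable $J_v$ is Gaussian with standard deviation $\lambda^2$ and mean at most $2/\lambda$ in modulus. For $\zeta\neq0$ we have $J_v/(1+\zeta J_v)=J_v-J_v^2/(J_v+1/\zeta)$. So the $s$-th absolute moment of this ratio is at most $C\lambda^{-4}\le\lambda^{-5}$, uniformly in $\zeta\in\mathbb C$.

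Each use of the two identities removes one site from $A$. Iterating from $A=\mathcal D\cap\Omega$, we get
$$\mathbf E_{\mathcal F}|q_y(v)|^s\le\sum_{n\ge1}\lambda^{-5n}\sum_{v_1,\dots,v_n}\prod_{i=1}^ng(v_i-v_{i-1}).\tag{5.4}$$
Here $v_0=y$, and the sum is over distinct $v_1,\dots,v_n\in\mathcal D$ with $v_n=v$.

**Step 2. Summation.** Give a step $x$ the weight
$$\mathsf w(x)=2\lambda^{-5}g(x)e^{\mu|x|}\le\lambda^{-6}(1+|x|)^{(2-d)s}e^{-\mu|x|}.$$
Let $Z(y)$ be the total weight of all nonempty paths from $y$ through distinct sites of $\mathcal D$. Call a step *short* if its length is at most $\rho$, and *long* otherwise.

By Proposition 4.2(b), such a path makes at most $n_0$ consecutive short steps, and there are at most $n_0$ choices for each. So the runs of short steps from a given point, including the empty run, have total weight at most $Z_0$.

By the second part of (b), the long steps from a given point have total weight at most
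$$\lambda^{-C}\sum_{r\ge\rho/2\text{ dyadic}}(1+pr^d)r^{(2-d)s}e^{-\mu r}\le\lambda^{-C}\big(\rho^{-1}+p\,\delta^{-1-(d-2)(1-s)/2}\big)\le\Gamma^{\theta/3}.$$
The last step uses $p/\delta\le\Gamma^{3\theta/4}$ and the choice of $s$. Decomposing paths at their long steps, we obtain
$$Z(y)\le Z_0\sum_{k\ge0}(\Gamma^{\theta/3}Z_0)^k\le2Z_0.$$
If $y$ is at distance more than $\rho$ from $\mathcal D$, then the first step is long, and $Z(y)\le2\Gamma^{\theta/3}Z_0$. The bounds (5.1) now follow from (5.4) and (5.3).

**Step 3. Proof of (5.2).** By (5.3) and (5.4), the left side of (5.2) is bounded by a sum over paths from $y$ to $x$ through $n\ge1$ distinct sites of $\mathcal D$. Such a path has a step of length at least $|x-y|/(n+1)$. For that step, $g\le C2^n(1+|x-y|)^{(2-d)s}$.

Deleting this step leaves a path from $x$ and a path from $y$, with $n$ steps in total. The sum is therefore at most
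$$C(1+|x-y|)^{(2-d)s}\big(Z(x)+Z(y)+Z(x)Z(y)\big),$$
and Step 2 gives (5.2). ∎

## 6 Location of the Edge

### 6.1 Proof of (1.3)

**Proposition 6.1.** *With $\delta=\Gamma^{1-\theta}$, we have $\nu([\bar E-\delta,\bar E+\delta])\to1$. In particular, $|E_*-\bar E|\le\Gamma^{1-\theta}$.*

*Proof.* Let $z=\bar E-\delta+i\delta$. The resolvent identity, applied twice, gives
$$\langle\psi,G(z)\psi\rangle=\frac{\|\psi\|_2^2}{E_0-z}-\frac{\langle\psi,J\psi\rangle-\langle J\psi,G(z)J\psi\rangle}{(E_0-z)^2}.$$
With probability tending to one, $\mathcal G$ holds and $|J|\le3/\lambda$ everywhere. The last numerator is then at most $C\lambda^{-1}Y$ in modulus, where
$$Y=\sum_{y\in\mathcal D}\Big(1+\sum_v|q_y(v)|\Big).$$
By (5.1), $\mathbf E_{\mathcal F}[Y^s]\le3Z_0|\mathcal D|\le\Gamma^{-o(1)}pL^d$. Markov's inequality shows that, with probability tending to one,
$$Y\le\Gamma^{-o(1)}pL^d\,L^{d(1-s)/s}\le\Gamma^{1-\theta/2}L^d.$$

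Let $\nu_\psi$ be the spectral measure of $H_{\mathbb T}$ at $\psi/\|\psi\|_2$, written in the variable $t=(E-\bar E)/\delta$. Let $f(t)=1/(t+1-i)$. We have shown that $\int f\,d\nu_\psi\to f(0)$ in probability.

Since $|f|^2=\operatorname{Im}f$, the quantity $|f-f(0)|^2$ is a real affine function of $f$ that vanishes at $f(0)$. Hence $\int|f-f(0)|^2d\nu_\psi\to0$, and so $\nu_\psi([-\frac12,\frac12])\to1$ in probability. By Proposition 4.2(c), we may replace $\psi$ by $\mathbf 1$. Lemma 3.1 concludes the proof. ∎

Applying Proposition 6.1 with $\theta/2$ in place of $\theta$ proves (1.3).

In Sections 6.2 and 7, all results of Sections 4–6.1 are used with $\theta/2$ in place of $\theta$. Then $|E_*-\bar E|=o(\delta)$ whenever $\delta\ge\Gamma^{1-\theta}$.

### 6.2 Proof of Theorem 1.8

Decoupling a cube of side $L$, from $\mathbb Z^d$ or in $\mathbb T$, is a perturbation of rank $O(L^{d-1})$. So $N(E)$ is within $C/L$ of the expected normalized counting function of $H_{\mathbb T}$.

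On $\mathcal G$, the operator $H_{\mathbb T}-\tilde H$ has rank at most $|\mathcal D|=o(\Gamma^{1-\theta}L^d)$. By Lemma 4.3, the number of eigenvalues of $\tilde H$ below $E_*+\delta$ is comparable to $\delta^{d/2}L^d$. This proves the first claim.

For the second claim, take a finitely supported $\varphi$ with $\mathcal E(\varphi)\le(1+\theta/4)\mathfrak S\|\varphi\|_4^2$. The event
$$\langle V,\varphi^2\rangle\le-(1+\theta/3)\mathfrak S\|\varphi\|_4^2$$
has probability $\Gamma^{(1+\theta/3)^2+o(1)}$, which is much larger than $\Gamma^{1+\theta}$. On this event, $\langle\varphi,H\varphi\rangle\le-2\delta_0\|\varphi\|_2^2$ for a constant $\delta_0>0$. Now use well separated translates of $\varphi$ as test functions, together with $E_*\to0$. ∎

## 7 Proof of Theorem 1.6

### 7.1 Upper Bounds

**Step 1. A finite-volume estimate.** Let $r=\lceil K\lambda^{-2}\delta^{-1/2}\rceil$, where $K$ is a large constant, so that $r\le\Gamma^{-1}\ll L$. Any $\Omega\subset Q_r(x)$ can be viewed as a subset of $\mathbb T$.

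Let $E\le E_*-\delta$ and $|u-x|=r$. On $\mathcal G$ we use (5.1) with $\delta/2$. On the complement we use Hölder's inequality and (R4) with $s'=(1+s)/2$. This gives
$$\mathbf E|G_\Omega(x,u;E)|^s\le CZ_0e^{-cK/\lambda^2}+C\lambda^{-1}\mathbf P[\mathcal G^c]^{c}\le\Gamma^{2d+2},\tag{7.1}$$
provided $K$ is large enough.

**Step 2. Iteration.** We follow [5]. Let $\Omega\subset\mathbb Z^d$ be finite and $|x-y|\ge r+2$. Put $Q=Q_r(x)$ and $Q^+=Q_{r+1}(x)$. Two resolvent identities give
$$G_\Omega(x,y)=\sum G_{\Omega\cap Q}(x,u)\,G_\Omega(u',v)\,G_{\Omega\setminus Q^+}(v',y).$$
The sum is over the edges $(u,u')$ of $\Omega$ leaving $Q$ and the edges $(v,v')$ of $\Omega$ leaving $Q^+$.

The sites $u'$ and $v$ lie in $Q^+\setminus Q$. The two outer factors are independent of each other and of the potential in this layer. By (R4) and (7.1),
$$\mathbf E|G_\Omega(x,y)|^s\le C\lambda^{-1}r^{2d}\,\Gamma^{2d+2}\max_{v'}\mathbf E|G_{\Omega\setminus Q^+}(v',y)|^s\le\Gamma\max_{v'}\mathbf E|G_{\Omega\setminus Q^+}(v',y)|^s.$$
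We iterate $k=\lfloor|x-y|/(r+2)\rfloor$ times and end with (R4). The result is the bound $C\lambda^{-1}\Gamma^k\le\Gamma^{k/2}$. Since $\log(1/\Gamma)/(r+2)\ge c\sqrt\delta$, this proves (1.5).

Part 2 follows from (1.5), (R4) and (R5).

### 7.2 Lower Bound

Let $E=E_*-\delta$ and $Q=Q_{\lfloor L/4\rfloor}(0)$. The difference $G_{Q_n(0)}(0,x)-G_Q(0,x)$ is a sum of $O(L^{d-1})$ terms $G_Q(0,u)G_{Q_n(0)}(u',x)$, with $u$ on the boundary of $Q$. By (1.5), (R4) and the Cauchy–Schwarz inequality, it is $o(\Gamma^d)$ in probability. By (4.2), the same is true of $\tilde G_{\mathbb T}(0,x)-\tilde G_Q(0,x)$.

On $\mathcal G$, Lemma 4.3 gives $\tilde G_{\mathbb T}(0,x;E)\ge c(1+|x|)^{2-d}$. With probability at least $1-Cp\rho^d=1-o(1)$, no site of $\mathcal D$ is within $\rho$ of $0$ or $x$. Then (5.2) shows that $G_Q(0,x)-\tilde G_Q(0,x)$ is $o((1+|x|)^{2-d})$ in probability. This proves Part 3. ∎

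## 8 Lower Bound for the Width

We now prove (1.4). Suppose that it fails along a sequence $\lambda\to0$, and put $\eta=2\Gamma^{1+\theta}$. By Lemma 3.1 and Proposition 6.1, there are a constant $a>0$ and energies $E$ such that
$$\nu_{\mathbb T}([E-\eta,E+\eta])\ge a,\qquad|E-\bar E|\le2\Gamma^{1-\theta}.\tag{8.1}$$
Let $z=E+i\eta$. In this section constants may also depend on $a$, and $f\cdot g=\sum_xf(x)g(x)$ denotes the bilinear pairing.

### 8.1 Critical Wells and Absorbers

Choose a finitely supported $\varphi\ge0$ with $\mathcal E(\varphi)\le(1+\theta/10)\mathfrak S\|\varphi\|_4^2$. Let $B\ni0$ be a cube containing its support, and let $X_0$ be the inverse of the matrix $(\mathfrak g(x-y))_{x,y\in B}$. Then $f\cdot X_0f$ is the least Dirichlet energy of an extension of $f$ to $\mathbb Z^d$.

Let $h=-t\varphi^2$, where $t>0$ is the smallest number for which $X_0+h$ is singular. By the definition of $\mathfrak S$ and the choice of $\varphi$,
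$$\mathfrak S\le\|h\|_2\le(1+\theta/10)\mathfrak S.$$
By the Perron–Frobenius theorem, $0$ is a simple eigenvalue of $X_0+h\ge0$, with a positive unit eigenvector $f_0$. Note that
$$f_0\cdot X_0\mathbf 1_B=|h|\cdot f_0>0.\tag{8.2}$$

Take $L$ to be a multiple of the side of $B$, and tile $\mathbb T$ by translates of $B$. Fix a small constant $\epsilon>0$. A block is *marked* if $V'$ is uniformly within $\epsilon$ of the translate of $h$ on that block. For small $\epsilon$, marked blocks lie in $\mathcal D$, so a block is marked with probability at most $p$.

Let $M$ be the indicator function of the union of the marked blocks. For $0\le\gamma\le\gamma_0:=\Gamma^{2\theta}$, set
$$u=(H_{\mathbb T}-i\gamma M-z)^{-1}\mathbf 1,\qquad F(\gamma)=L^{-d}\,\mathbf E[\mathbf 1\cdot u].$$
We have $\|u\|_2\le L^{d/2}/\eta$, and the equation for $u$ gives $\|Vu\|_2\le CL^{d/2}/\eta$. Write $u_B$ for the restriction of $u$ to $B$. By stationarity of the blocks,
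$$\mathbf E\big[\|u_B\|^2+\|(Vu)_B\|^2\big]\le C\eta^{-2}.\tag{8.3}$$

Let $\mathsf G$ be the $B\times B$ block of the resolvent that defines $u$. By the Schur complement formula,
$$\mathsf G=(X+V_B-i\gamma M_B)^{-1},\qquad u_B=\mathsf G\,\mathsf a.\tag{8.4}$$
Here the complex symmetric matrix $X$ and the vector $\mathsf a$ depend only on the noise outside $B$, and $\operatorname{Im}X\le-\eta$.

### 8.2 Proof of (1.4)

**Step 1. The absorbers barely change $F$.** We have
$$F'(\gamma)=i|B|^{-1}\,\mathbf E[M(0)\,u_B\cdot u_B].$$
Let $Y=\mathbf 1\cdot u$. Its derivative with respect to $V''_B$ in the direction $\mathbf 1_B$ is $-u_B\cdot u_B$. Use a superscript $\circ$ for quantities computed after an independent resampling of $(V'_B,V''_B)$. Gaussian integration by parts gives
$$\mathbf E[M(0)\,u_B\cdot u_B]=-\lambda^{-4}\,\mathbf E\big[M(0)(Y-Y^\circ)\,\mathbf 1_B\cdot V''_B\big].$$
We could subtract $Y^\circ$ because $M(0)Y^\circ$ is independent of the centered vector $V''_B$.

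Let $D$ be the difference of the two complex potentials, which is supported in $B$. Then
$$Y-Y^\circ=-u^\circ\cdot Du^\circ+Du^\circ\cdot\mathsf G\,Du^\circ.$$
When $B$ is marked, it follows that
$$|Y-Y^\circ|\le C(1+\|V''_B\|)^2(1+\|\mathsf G\|)\big(\|u_B^\circ\|^2+\|(V^\circ u^\circ)_B\|^2\big).$$

Integrate first over $V''_B$, starting with the direction $\mathbf 1_B$. By (8.4), (R6) and $\|\mathsf G\|\le1/\eta$, this costs a factor of at most $\lambda^{-C}\log(1/\eta)$. The last factor above is independent of $(V'_B,V''_B)$, and it obeys (8.3). Hence $|F'(\gamma)|\le\lambda^{-C}p\,\eta^{-2}$.

Since $\gamma_0p/\eta\le\Gamma^{3\theta/4}$, we get $F(\gamma_0)-F(0)=o(1/\eta)$. By (8.1), $\operatorname{Im}F(0)\ge a/(2\eta)$. Therefore
$$|F(\gamma_0)|\ge a/(3\eta).\tag{8.5}$$
From now on $\gamma=\gamma_0$.

**Step 2. The environment of a block is nearly free.** We claim that, in probability,
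$$X\to X_0\qquad\text{and}\qquad\|\operatorname{Im}X\|=o(\gamma).\tag{8.6}$$

Let $\delta=\Gamma^{1-\theta}$ and $\tilde G=(\tilde H-E_0+\delta)^{-1}$. Write $H_{\mathbb T}-i\gamma M-z=\tilde G^{-1}+D_1$. With probability tending to one, $|D_1|\le4\lambda^{-1}\mathbf 1_{\mathcal D}+C\delta$.

For $x\in B$, let $r_x=D_1\tilde G\delta_x$. With probability tending to one, $\mathcal D$ does not meet $Q_\rho(0)$. Also,
$$\mathbf E\sum_{v\in\mathcal D,\ |v|>\rho}|v|^{4-2d}\le Cp/\rho.$$
So (4.2) gives $\|r_x\|_2^2\le\Gamma^{1+1/(2d)-\theta/2}$ with probability tending to one. The resolvent identity, applied twice, now yields for $x,y\in B$
$$|\mathsf G(x,y)-\tilde G(x,y)|\le C\|r_y\|_2+\|r_x\|_2\|r_y\|_2/\eta=o(\gamma).$$
Here we used $\theta<1/(10d)$.

The kernel $\tilde G$ is real. On $B$ it differs from $(-\Delta+\delta)^{-1}$ by at most
$$C\sum_v(1+|v|)^{4-2d}|W_v-E_0|,$$
which tends to zero in probability. So $\mathsf G\to X_0^{-1}$ and $\operatorname{Im}\mathsf G=o(\gamma)$. Since $V_B\to0$ and $B$ is unmarked with probability tending to one, (8.4) gives (8.6).

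**Step 3. The incoming field is large.** The equation for $u$ and the Cauchy–Schwarz inequality give $L^{-d}\mathbf E\|\Delta u\|_1=o(1/\eta)$. For fixed $b>0$, write
$$u=b(-\Delta+b)^{-1}u-(-\Delta+b)^{-1}\Delta u.$$
This shows that $L^{-d}\mathbf E\|\nabla u\|_1\le C\sqrt b/\eta+o(1/\eta)$. Since $b$ is arbitrary, $\mathbf E|u(x)-u(0)|=o(1/\eta)$ for $x\in B$.

By (8.5), we get $|\mathbf E[u(0)]|\ge a/(4\eta)$. By (8.3) and the Paley–Zygmund inequality, $|u(0)|\ge c/\eta$ with probability at least $c$. Moreover, by (8.4) and (8.6),
$$\mathsf a=u(0)X_0\mathbf 1_B+o(1/\eta)\qquad\text{in probability}.$$

In view of (8.2), there is a constant $\epsilon_0>0$, depending only on $h$ and $B$, such that the following event $\mathcal A$ has probability at least $c$:
$$\|X-X_0\|\le\epsilon^2,\qquad\|\operatorname{Im}X\|\le\gamma,\qquad|f\cdot\mathsf a|\ge c/\eta\ \text{ whenever }\|f-f_0\|\le\epsilon_0.$$
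This event depends only on the noise outside $B$.

**Step 4. Resonant blocks absorb too much.** Fix an exterior configuration in $\mathcal A$. Call $B$ *resonant* if it is marked, $\|V''_B\|_\infty\le\epsilon/8$, and the lowest eigenvalue of $\operatorname{Re}X+V_B$ lies in $[-\gamma,\gamma]$.

In that case, for small $\epsilon$, the corresponding real unit eigenvector $f$ can be chosen within $\epsilon_0$ of $f_0$. Hence
$$c/\eta\le|f\cdot\mathsf a|=|f\cdot(X+V_B-i\gamma)u_B|\le3\gamma\|u_B\|.\tag{8.7}$$

To estimate the probability of resonance, write $V'_B=h+v+t\mathbf 1_B$ with $v\perp\mathbf 1_B$. Suppose that $\|v\|_\infty\le\epsilon/4$ and $\|V''_B\|_\infty\le\epsilon/8$. At $t=0$, the lowest eigenvalue has modulus at most $\epsilon/2$, and it moves at unit speed with $t$. So $B$ is resonant for all $t$ in an interval of length $2\gamma$.

On the marked set, the density of $V'_B$ is at least $\Gamma^{1+\theta/2}$ if $\epsilon$ is small. The conditional probability of resonance is therefore at least $c\gamma\Gamma^{1+\theta/2}$.

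Finally, the equation for $u$ gives $\operatorname{Im}(\mathbf 1\cdot u)=\eta\|u\|_2^2+\gamma\|Mu\|_2^2$. With (8.7), we obtain
$$\frac1\eta\ge\operatorname{Im}F(\gamma)\ge\frac\gamma{|B|}\,\mathbf E\big[M(0)\|u_B\|^2\big]\ge c\,\gamma\cdot\gamma\Gamma^{1+\theta/2}\cdot\frac1{\gamma^2\eta^2}=\frac{c\,\Gamma^{1+\theta/2}}{\eta^2}.$$
Thus $\eta\ge c\Gamma^{1+\theta/2}$, which contradicts $\eta=2\Gamma^{1+\theta}$. This proves (1.4). ∎

## A Appendix: Expansion of the Band Edge

We work in $L^2(\mathbf P)$. Let $K=(-\Delta+\lambda^2)^{-1}$, and set
$$f_1=-KV_0,\qquad E_1=\mathbf E[V_0f_1],\qquad f_2=-K(V_0f_1-E_1),\qquad f=1+f_1+f_2.$$
The convolution kernel of $K$ lies between $0$ and $\mathfrak g\in\ell^2$. Hence $E_1=-\mathfrak g(0)\lambda^2+O(\lambda^4)$. Wick's formula gives $\|f_1\|\le C\lambda$, $\|f_2\|\le C\lambda^2$ and $\|V_0f_2\|\le C\lambda^3$.

A direct computation shows that
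$$(\mathbf H-E_1)f=V_0f_2-(\lambda^2+E_1)(f_1+f_2),$$
which has norm $O(\lambda^3)$. Since $\|f-1\|\le C\lambda$, for every $b>0$ we have
$$\nu\big(\{|E-E_1|>b\lambda^3\}\big)^{1/2}\le C\lambda+C/b.$$
Taking $b$ large gives $E_*=E_1+O(\lambda^3)$, which completes the proof of Theorem 1.5. ∎
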